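\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\var}{\operatorname{var}}
\def\eps{\varepsilon}
\def\fin{\hfill$\Box$}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{de}[thm]{Definition}

\begin{document}
\title{Absence of Localization without Critical Energies for Weakly Correlated Random Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the one-dimensional Anderson model at arbitrary disorder, with an i.i.d.\ potential $\omega_x$ of bounded density, and add to it a stationary correction $W(T^x\omega)$. Let $\varphi$ be any sequence decreasing more slowly than every exponential. We construct an arbitrarily small $W$, on which the variables at distance greater than $n$ have an effect of at most $\varphi(n)$, such that the Lyapunov exponent is bounded away from zero at all energies and yet the spectrum is almost surely purely singular continuous. Weak short range correlations can therefore destroy every bound state, and no critical energy is needed for this. The condition on $\varphi$ is optimal, since exponential decay forces pure point spectrum. Even with exponential decay and a uniformly positive Lyapunov exponent, however, we show that one can have
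$$\E\,\sup_t\,\langle\psi_t,|X|^q\psi_t\rangle=\infty\qquad\mbox{for all }q>0,$$
where $\psi_t$ is the wave packet started at the origin.
\end{abstract}

\section{Introduction}

The operators of this paper are small correlated perturbations of the one-dimensional Anderson model. Let $\omega=(\omega_x)_{x\in\Z}$ be i.i.d.\ random variables with a bounded density of compact support, and let $T$ be the shift. Given a bounded measurable function $W$ of $\omega$, we set, for $u\in\ell^2(\Z)$,
\begin{equation}\label{eq:H}
(H_\omega u)(x)=u(x-1)+u(x+1)+V_\omega(x)u(x),\qquad V_\omega(x)=\omega_x+W(T^x\omega).
\end{equation}
The range of the correlations is measured by
$$\var_nW=\sup\{|W(\omega)-W(\omega')|:\ \omega_x=\omega'_x\mbox{ for }|x|\le n\},\qquad n\ge0 .$$
Thus $V_\omega$ lies uniformly within $\var_nW$ of a sequence whose values at distance greater than $2n$ are independent. For $W=0$ the spectrum is pure point and wave packets do not spread \cite{KS}.

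Whether short range correlations can undo this has been discussed since Dunlap, Wu and Phillips found superdiffusion in the random dimer model \cite{DWP}. De Bi\`evre and Germinet \cite{DBG} proved that this model nevertheless has pure point spectrum, and that it is dynamically localized away from finitely many critical energies, at which the Lyapunov exponent vanishes. The transport produced by such energies was established in \cite{JSS,JS}. Localization away from a finite set of energies has since been proved for random words \cite{DSS}, for potentials depending on finitely many i.i.d.\ variables \cite{DGK}, and for locally constant or small H\"older potentials over subshifts of finite type with a fixed point \cite{ADZ1,ADZ2}. These results suggest a general rule: when correlations decay quickly, the zeros of the Lyapunov exponent are the only obstacle to localization.

We show that this rule is false, and we find where it breaks down. Our main result, Theorem \ref{thm:main}, gives at any disorder an arbitrarily small $W$ for which the Lyapunov exponent is uniformly positive and $H_\omega$ has no eigenvalue at all. The decay of $\var_nW$ can be as close to exponential as one likes, for instance $\exp(-n/\log(n+3))$. With exponential decay the spectrum is pure point (Theorem \ref{thm:pp}), but the usual dynamical bounds can still fail (Theorem \ref{thm:dyn}).

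The ergodic examples known to us with a positive exponent and no eigenvalues rest on near repetitions or near symmetries of the potential \cite{AS,JSim}. Repetitions are also behind the generic result of \cite{BD} and the mixing example of \cite{FQ}. A potential that is uniformly close to an i.i.d.\ sequence has neither property. In another direction, localization is unstable under rank one perturbations \cite{Go,DMS}. There, however, the value at a single site is tuned to the entire realization, with no control on the range of the dependence, and stationarity is lost.

Our method is the following. A correction of size $\delta$, which uses distant variables only with exponentially small weight, can round a positive fraction of the eigenvalues to a grid of mesh of order $\delta$. With a probability independent of $\delta$, a state then finds another one with the same energy at a distance of order $1/\delta$, and the two hybridize. The rounding concentrates the density of states, which may lower the Lyapunov exponent. We repair this by a random shift of size $e^{-o(1/\delta)}$, constant over stretches much longer than $1/\delta$. Subexponential decay is exactly what allows such a shift. Repeating the operation splits every atom of the spectral measure.

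Adjusting a potential in order to prescribe eigenvalues goes back to Craig \cite{Cr} and P\"oschel \cite{Po}, resonant pairs go back to Mott \cite{Mo}, and our use of Baire's theorem follows Simon \cite{Si}. We stress that $W$ is specially designed. We make no claim that a given natural model is delocalized, and we obtain no rate of spreading.

\section{Theorems and Delocalization}\label{sec:thm}

The eigenvalue equation $H_\omega u=Eu$ is solved by the transfer matrices $S^E_v$, which define the Lyapunov exponent:
$$S^E_v=\begin{pmatrix}E-v&-1\\1&0\end{pmatrix},\qquad
\gamma(E)=\inf_n\frac1n\,\E\log\|S^E_{V_\omega(n-1)}\cdots S^E_{V_\omega(0)}\| .$$
We write $\gamma_A$ for the exponent of the Anderson model $W=0$. It is continuous, and $\min\gamma_A>0$ by Furstenberg's theorem. The canonical basis of $\ell^2(\Z)$ is $(e_x)$. As in \cite{DBG},
$$r^{(q)}_{\psi,I}(t)=\big\||X|^{q/2}e^{-itH_\omega}P_I(H_\omega)\psi\big\|^2,$$
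where $P_I$ is the spectral projector of the interval $I$. The standard tools (Thouless formula, spectral averaging, eigenfunction expansions, the Ishii--Pastur and RAGE theorems) can be found in \cite{AW,CL}.

\begin{de}
A modulus is a nonincreasing sequence $\varphi(n)\in\,]0,1]$, $n\ge0$. It is subexponential if $n^{-1}\log\varphi(n)\to0$. We put
$$\|W\|_\varphi=\sup|W|+\sup_n\,\var_nW/\varphi(n).$$
\end{de}

Here is the main result.

\begin{thm}\label{thm:main}
Let $\varphi$ be a subexponential modulus and let $\eps>0$. There exists $W$ with $\|W\|_\varphi\le\eps$ such that, for $H_\omega$ as in (\ref{eq:H}):

\noindent(i) $\gamma(E)\ge\gamma_A(E)-\eps$ for all $E\in\R$, and $\inf\gamma>0$;

\noindent(ii) with probability one, the spectrum is purely singular continuous;

\noindent(iii) with probability one, $\sup_tr^{(q)}_{\psi,I}(t)=\infty$ for all $q>0$ and all $I,\psi$ with $P_I(H_\omega)\psi\ne0$.
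\end{thm}

Two further statements describe the borderline of exponential decay.

\begin{thm}\label{thm:pp}
Suppose that $\var_nW\le Ce^{-\beta n}$ for some $\beta>0$, and that $\inf\gamma>0$. Then, with probability one, $H_\omega$ has pure point spectrum and exponentially decaying eigenfunctions.
\end{thm}

\begin{thm}\label{thm:dyn}
Let $\varphi(n)=e^{-\beta n}$ with $0<\beta\le10^{-4}\min\gamma_A$, and let $\eps>0$. There exists $W$ with $\|W\|_\varphi\le\eps$ for which (i) of Theorem \ref{thm:main} holds and
$$\E\,\sup_tr^{(q)}_{e_0,\R}(t)=\infty\qquad\mbox{for all }q>0 .$$
Moreover, with probability one there are pairs $x,z$ with $|z-x|$ arbitrarily large, $|x|\le|z-x|^2$ and $\sup_t|\langle e_z,e^{-itH_\omega}e_x\rangle|>|z-x|^{-1}$.
\end{thm}

{\em Remark}: Theorem \ref{thm:pp} is included to show that the hypothesis on $\varphi$ in Theorem \ref{thm:main} is optimal. It should be compared with \cite{ADZ2}, where localization for H\"older potentials is derived from a uniform large deviation estimate. The last assertion of Theorem \ref{thm:dyn} excludes any bound $Ce^{|x|^\eps}e^{-c|z-x|}$, $\eps<1/2$, on the propagator. This is the kind of bound that the semi-uniform estimate of \cite{DBG} provides. At strong disorder, $\beta$ can be as large as one wishes.

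\medskip
In this section we deduce Theorem \ref{thm:main} from Proposition \ref{prop} below. That proposition is proved in section \ref{sec:pairs}, and the other two theorems in section \ref{sec:exp}.

\medskip
\noindent{\bf Proof of Theorem \ref{thm:main}:}
Put $f(\omega)=\omega_0+W(\omega)$, so that $V_\omega(x)=f(T^x\omega)$. Let $\mu_\omega$ be the spectral measure of $e_0$, let $\nu_f=\E\mu_\omega$ be the density of states, and write $\gamma_f$ for the exponent. Set $\gamma_0=\frac12\min\gamma_A$ and $B=\sup|\omega_0|+2$. We may assume $\eps<\min(1,\gamma_0)$. All the potentials we construct are bounded by $B$.

The Thouless formula gives
\begin{equation}\label{eq:thouless}
\gamma_f(E)-\gamma_{f'}(E)=\int_0^\infty(\nu_{f'}-\nu_f)([E-t,E+t])\,\frac{dt}t .
\end{equation}
The integrand vanishes for $t$ outside an interval of length $2B+4$. If $\nu_f$ has a bounded density and $\sup|f'-f|\le3\delta$, then $(\nu_{f'}-\nu_f)(J)=O(\delta)$ for all intervals $J$. In that case, for $t_0\le1$ and uniformly in $E$,
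\begin{equation}\label{eq:far}
\mbox{the range $t\ge t_0$ contributes $O(\delta\log(2/t_0))$ to (\ref{eq:thouless}).}
\end{equation}

We shall need a supply of independent variables. Cut the support of $\omega_0$ into intervals of length less than $\eps/2$, and call the interval containing $\omega_x$ its label. Given the label, $\omega_x$ has no atoms. Hence there are functions $\xi^0_x,\xi^1_x,\dots$ of $\omega_x$ which are uniform on $[0,1]$, mutually independent, and independent of the label. Let $f_0$ be a function of $\xi^0_0$ and the label at $0$ which has the same law and the same label as $\omega_0$.

Call $f$ {\em regular} if $f=U+\lambda\xi^k_0$ with $\lambda>0$, where $U$ depends only on the labels and the $\xi^j_x$ with $j<k$ and $|x|\le D$, for some $k$ and $D$. By Wegner's estimate, $\nu_f$ then has density at most $1/\lambda$. Define
$$\X_0=\{f\mbox{ regular}:\ \|f-\omega_0\|_\varphi<\eps,\ \ \sup_E|\gamma_f-\gamma_A|<\eps\},$$
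and let $\X$ be the closure of $\X_0$ for $\|\cdot\|_\varphi$. It is a complete metric space. By (\ref{eq:thouless}), (\ref{eq:far}) and Wegner's estimate, $f_0+\lambda\xi^1_0\in\X_0$ for small $\lambda$. Since $\gamma_f(E)$ is upper semicontinuous in $f$, every $f\in\X$ satisfies (i), with $\inf\gamma_f>\gamma_0$.

The point spectrum is measured by
$$\Phi(f)=\E\sum_E\mu_\omega(\{E\})^2 .$$
This is the decreasing limit of the continuous functionals
$$\Phi_n(f)=\E\iint(1-n|E-E'|)_+\,d\mu_\omega(E)\,d\mu_\omega(E'),$$
so it is upper semicontinuous.

\begin{prop}\label{prop}
Let $f\in\X_0$ and $w>0$ satisfy $\Phi(f)\ge2w$. There are constants $a,\rho_0,\kappa_0,C>0$ with the following property. For $0<\kappa\le\kappa_0$ and all small $\delta$, there exist a function $g$ and an event $\mathcal P$, involving only the variables used by $f$ and one more sequence $\xi^j$, such that:

\noindent(i) $\sup|g|\le\delta$ and $\var_ng\le C\delta^{1/2}e^{-an/4}$ for all $n$;

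\noindent(ii) $\mathcal P$ depends only on the sites $|x|\le C/\delta$, and $\PP(\mathcal P)\ge\kappa\rho_0/4$;

\noindent(iii) let $\omega\in\mathcal P$, and let $H'$ have a bounded potential which, for $|x|\le C/\delta$, equals $(f+g)(T^x\omega)$ plus a constant, up to an error of at most $e^{-C\kappa/\delta}$. Then the spectral measure of $e_0$ for $H'$ gives mass at least $w/7$ to each of two disjoint intervals, whose union has diameter at most $\delta$. Moreover, for some $t$ and some $y\in[\kappa/(C\delta),C/\delta]$,
$$\sum_{|z-y|\le y/2}|\langle e_z,e^{-itH'}e_0\rangle|^2\ge w/4 .$$

\noindent One can arrange either {\rm(A)} that $\rho_0$ and $\kappa_0$ depend only on $w,B,\gamma_0$, or {\rm(B)} that $a=\gamma_0/200$.
\end{prop}

Fix $w>0$ and $f\in\X_0$ with $\Phi(f)\ge2w$, and apply the proposition in form (A), with $\kappa=\kappa_0$. Let $\tilde g(\omega)$ be the value of $g$ after the $\omega_x$ with $|x|>\delta^{-2}$ have been replaced by a fixed value. Put $\lambda'=\frac12e^{-C\kappa/\delta}$. For small $\delta$ we have $\sup|\tilde g-g|\le\lambda'$, and $\tilde g$ also satisfies (i).

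Since $\varphi$ is subexponential, we can choose integers $M=M(\delta)$ with
$$M\delta\to\infty,\qquad\delta\log\varphi(M)\to0 .$$
Put $\eta=\delta\varphi(M)$, and take three unused sequences $\zeta,\zeta',\xi'$ among the $\xi^j$, with $\xi'$ last. Let $m(x)$ be the leftmost point of $[x-M,x+M]$ where $\zeta$ is maximal, and set $\theta_x=\zeta'_{m(x)}$. We have $m(x)\ne m(x+1)$ with probability at most $1/M$. Between these jumps $\theta$ is constant, and given $\zeta$ it is uniformly distributed. Define the regular function
$$f_\delta=f+\tilde g+\eta\theta_0+\lambda'\xi'_0 .$$
Since $\|\eta\theta_0\|_\varphi\le2\delta$, we have $\|f_\delta-f\|_\varphi\to0$.

We claim that $\gamma_{f_\delta}\to\gamma_f$ uniformly. Cutting the chain at a jump of $m$ is a perturbation of rank two, and each resulting block is shifted by a uniform variable in $[0,\eta]$. Together with Wegner's estimate, this gives
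$$\nu_{f_\delta}(J)\le\min\big(|J|/\eta+4/M,\ |J|/\lambda'\big)$$
for every interval $J$. In (\ref{eq:thouless}), the range $t\ge\eta^2$ contributes $O(\delta\log(1/\eta))=o(1)$ by (\ref{eq:far}). The range $\lambda'^2\le t\le\eta^2$ contributes $O(\eta+1/(M\delta))$, and the range $t\le\lambda'^2$ contributes $O(\lambda')$. This proves the claim, so $f_\delta\in\X_0$ for small $\delta$.

With probability $1-o(1)$, $\theta$ is constant on $|x|\le C/\delta$. So (iii) applies to $f_\delta$ with probability at least $\kappa_0\rho_0/5$. The two intervals it provides contribute off the diagonal to $\Phi_n$. Hence, for fixed $n$ and small $\delta$,
$$\Phi_n(f_\delta)\ge\Phi(f_\delta)+c,\qquad c=(w/7)^2\kappa_0\rho_0/5 .$$
Letting $\delta\to0$ and then $n\to\infty$, we find $\limsup_\delta\Phi(f_\delta)\le\Phi(f)-c$.

The constant $c$ does not depend on $f$. Therefore finitely many arbitrarily small steps inside $\X_0$ bring $\Phi$ below $2w$. The open set $\{\Phi<2w\}$ is thus dense in $\X$ for every $w>0$, and by Baire's theorem $\Phi=0$ on a dense $G_\delta$ subset of $\X$.

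For such an $f$, stationarity shows that almost surely no $e_x$ has an atom in its spectral measure, so there are no eigenvalues. The Ishii--Pastur theorem excludes absolutely continuous spectrum, which gives (ii). The RAGE theorem then gives (iii). \fin

\section{Resonant pairs}\label{sec:pairs}

\noindent{\bf Proof of Proposition \ref{prop}:}
We write $f=U+\lambda\xi_0$ and $V=V_\omega$. Constants $C$ may depend on $f$ and $w$, but not on $\delta$ or $\kappa$. The symbol $o(1)$ refers to $\delta\to0$ with $\kappa$ fixed. Energies satisfy $|E|\le B+2$, so that $b=2B+5$ bounds $\|H-E\|$ and $\|S^E_v\|$. Intervals of sites are subsets of $\Z$.

For a finite set $I$, let $H_I$ be the restriction of $H_\omega$, and put
$$G_I=(H_I-E)^{-1},\qquad\tau_I=|\det(H_I-E)|^{-1}\ge b^{-|I|}.$$
A superscript $g$ means that a sequence $g$ has been added to the potential. By Cramer's rule, $\tau_I=|G_I(x,x)|\,\tau_{I\setminus\{x\}}$, and for $x\le y$ in $I=[c,d]$,
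\begin{equation}\label{eq:cramer}
|G_I(x,y)|=\tau_I\,/\,(\tau_{[c,x[}\,\tau_{]y,d]}).
\end{equation}

\medskip\noindent\underline{Step a). Decay of the Green function.}
We begin with a fractional moment bound of a familiar type \cite{AW}.

\begin{lem}\label{lem:fm}
There are $s\in\,]0,1/2]$ and $\gamma_1>\gamma_0$ such that $\E|G_I(x,y)|^s\le Ce^{-s\gamma_1|x-y|}$ for all $E$, all intervals $I$ and all $x,y\in I$.
\end{lem}

\noindent{\bf Proof:}
As a function of $\xi_x$, $G_I(x,x)$ has the form $(\lambda\xi_x-c)^{-1}$. So there is $A\ge1$ such that the average of $|G_I(x,x)|^s$ over $\xi_x$ is at most $A^s$, for all $s\le1/2$. Removing a site from $I$ therefore costs at most a factor $A^s$ in $\E\tau_I^s$. Remove sites from an interval so as to leave blocks of length $m$ separated by $2D$ sites. These blocks are independent, whence
$$\E\tau_I^s\le A^{s(m+2D)}\big(A^{2Ds}\,\E\tau_{[1,m]}^s\big)^{\lfloor|I|/(m+2D)\rfloor}.$$

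The finite volume densities of states converge weakly and are bounded by $1/\lambda$. So $-m^{-1}\E\log\tau_{[1,m]}\to\gamma_f(E)$ uniformly in $E$. For fixed $m$, $s^{-1}\log\E\tau^s_{[1,m]}\to\E\log\tau_{[1,m]}$ uniformly as $s\to0$, because $\tau_{[1,m]}\ge b^{-m}$ and $\E\tau_{[1,m]}^{1/2}\le A^{m/2}$. Fix $\gamma_1\in\,]\gamma_0,\inf\gamma_f[$, then take $m$ large and $s$ small. We obtain $\E\tau_I^s\le Ce^{-s\gamma_1|I|}$.

Finally, for $x<y$, (\ref{eq:cramer}) gives $|G_I(x,y)|=|G_I(x,x)\,G_{I\setminus\{x\}}(y,y)|\,\tau_{]x,y[}$. Average over $\xi_x$ and then over $\xi_y$. \fin

\medskip
Fix $K_1\ge3$ with $1-2/K_1\ge e^{-\gamma_0/2}$, and set
$$\ell=\lceil50\gamma_0^{-1}\log(1/\delta)\rceil,\qquad\alpha=\gamma_0/10 .$$
An interval $I$ is {\em good} at $E$ if
$$\operatorname{dist}(E,\sigma(H_I))\ge K_1\delta\qquad\mbox{and}\qquad\tau_I\le e^{-\gamma_0|I|}.$$
By Wegner's estimate and Lemma \ref{lem:fm}, an interval of length between $\ell-1$ and $C\ell$ is good with probability $1-o(1)$, uniformly in $E$.

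A {\em good chain} is a sequence $x_0<\dots<x_m$ with steps at least $\ell$, such that all the intervals $]x_j,x_{j+1}[$ and $]x_{j-1},x_{j+1}[$ are good.

\begin{lem}\label{lem:chain}
Let $x_0<\dots<x_m$ be a good chain, $\Lambda=\,]x_0,x_m[$ and $\|g\|_\infty\le\delta$. Then $\|G^g_\Lambda\|\le1/\delta$. The solution of $H^gu=Eu$ in $\Lambda$ with $u(x_0)=1$ and $u(x_m)=0$ satisfies
$$|u(z)|\le2\delta^{-1}e^{-\gamma_0(x_j-x_0)/4}\qquad\mbox{for }x_j\le z\le x_{j+1}.$$
The same holds with the two ends exchanged.
\end{lem}

\noindent{\bf Proof:}
Allow first $\|g\|_\infty\le2\delta$. The eigenvalues of a good interval $I$ then move by at most $2\delta$. Hence $\|G_I^g\|\le1/\delta$ and
$$\tau^g_I\le(1-2/K_1)^{-|I|}\tau_I\le e^{-\gamma_0|I|/2}.$$
Let $u$ be any solution in $\Lambda$, and let $k_j=e^{-\gamma_0(x_{j+1}-x_j)/4}$. Express $u(x_j)$ through the Green function of $]x_{j-1},x_{j+1}[$ and use (\ref{eq:cramer}):
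\begin{align*}
|u(x_j)|&\le\delta^{-1}\big(\tau^g_{]x_{j-1},x_j[}|u(x_{j-1})|+\tau^g_{]x_j,x_{j+1}[}|u(x_{j+1})|\big)\\
&\le\tfrac12k_{j-1}|u(x_{j-1})|+\tfrac12k_j|u(x_{j+1})| .
\end{align*}
If $u(x_m)=0$, descending induction gives $|u(x_j)|\le k_{j-1}|u(x_{j-1})|$. Between $x_j$ and $x_{j+1}$ we have $|u|\le\delta^{-1}(|u(x_j)|+|u(x_{j+1})|)$. This proves the decay.

It also shows that a solution vanishing at both ends is zero, so that $E\notin\sigma(H^g_\Lambda)$. Applying this to $g+c$ for all constants $|c|\le\delta$ gives the norm bound. \fin

\medskip\noindent\underline{Step b). Selected sites.}
Given a site $x$, an interval $\Lambda\ni x$, an energy $E$ and a sequence $g$, let $u$ be the function which equals $1$ at $x$, vanishes outside $\Lambda$, and solves $H^gu=Eu$ on $\Lambda\setminus\{x\}$. Put
$$F_x(\Lambda,g)=E-V(x)-u(x+1)-u(x-1).$$
This does not depend on $g(x)$, and $u$ is an eigenfunction of $H^g_\Lambda$ exactly when $g(x)=F_x(\Lambda,g)$. The resolvent identity gives
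\begin{equation}\label{eq:deriv}
\partial F_x/\partial g(z)=-u(z)^2,\qquad z\ne x .
\end{equation}
If one end of $\Lambda$ is moved, so that $u$ becomes $u'$, then $F_x$ changes, up to sign, by the Wronskian
\begin{equation}\label{eq:wr}
u(z)u'(z+1)-u(z+1)u'(z).
\end{equation}
This may be evaluated anywhere between $x$ and the nearer of the two ends.

Let $h=w\delta/4$ and $\mathcal E=h\Z\cap[-B-2,B+2]$. Using a new sequence $\xi^j$, {\em mark} each site independently with probability $p$. Let $I_x=\,]x-\ell,x+\ell[$, and write $\bar u$ for the function $u$ associated with $I_x$ and $g=0$. A site $x$ is {\em selected} if it is marked and if, for some $E\in\mathcal E$:

\smallskip
\noindent(S1) both halves of $I_x\setminus\{x\}$ are good, and their spectra are at distance at least $\delta^{1/2}$ from $E$;

\noindent(S2) $|F_x(I_x,0)|\le\delta/4$;

\noindent(S3) $\|\bar u\|^2\le2/w$ and $\sum_{z\ne x\ \rm marked}e^{a|z-x|}\bar u(z)^2\le1/8$.

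\smallskip\noindent We call $E_x$ the smallest such $E$.

\begin{lem}\label{lem:sel}
One can choose $p$ and $a\in\,]0,\gamma_0/200]$ so that, for small $\delta$, the origin is selected with probability at least $\rho_0=wp/5$. One may impose either $p=w/48$ or $a=\gamma_0/200$.
\end{lem}

\noindent{\bf Proof:}
Since $\Phi(f)\ge2w$, the measure $\mu_\omega$ has an atom of mass at least $w$ with probability at least $w$. We work on this event. Choose such an atom $E'$ measurably and independently of $\delta$. Its eigenfunction, normalized by $\psi(0)=1$, has $\|\psi\|^2\le1/w$. Let $E$ be a point of $\mathcal E$ nearest to $E'$.

Suppose $\mathcal B_e$, $e\in\mathcal E$, are events that do not involve $\xi_0$. Spectral averaging over $\xi_0$ bounds the probability that $\mathcal B_E$ occurs by
$$w^{-1}\sum_e\E\big[1_{\mathcal B_e}\,\mu_\omega([e-h/2,e+h/2])\big]\le C\max_e\PP(\mathcal B_e).$$
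So (S1) fails at $E$ with probability $o(1)$. Moreover, by Lemma \ref{lem:fm} there is a constant $\Gamma$ such that, outside an event of probability $w/2$,
\begin{equation}\label{eq:Gamma}
|G_I(z,z')|\le\Gamma e^{-\gamma_0|z-z'|}
\end{equation}
whenever $I$ is a half of $I_0\setminus\{0\}$, $z\in I$, and $z'$ is an endpoint of $I$.

On $I=\,]0,\ell[$ we have $(H_I-E)(\psi-\bar u)=(E'-E)\psi-\psi(\ell)e_{\ell-1}$. By (S1) and (\ref{eq:Gamma}),
$$\|\psi-\bar u\|_{\ell^2(I)}\le C\delta^{1/2}+C|\psi(\ell)|,$$
which tends to zero in probability. The left half is similar. So $\|\bar u\|^2\le2/w$ outside a further event of probability $o(1)$. Pairing $(H-E)\bar u$ with $\psi$ gives
$$F_0(I_0,0)=(E-E')\langle\psi,\bar u\rangle+\sum_\pm\psi(\pm\ell)\,\bar u(\pm(\ell-1)).$$
The first term is at most $\sqrt2\,\delta/8$ in absolute value, and the second is $o(\delta)$ by (S1). Hence (S2) holds.

By (\ref{eq:Gamma}), $\sum_ze^{a|z|}\bar u(z)^2$ is bounded by a constant $\Sigma$ for $a\le\gamma_0/200$. If $a$ is small enough, we can take $\Sigma=3/w$. Let $p=1/(16\Sigma)$. The marks are independent of all the above. By Markov's inequality, the origin is marked and (S3) holds with conditional probability at least $p/2$. The total probability is at least $(w/2-o(1))p/2$. \fin

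\medskip
Let $x$ be selected. An interval $\Lambda=\,]x^-,x^+[$ containing $x$ is {\em admissible} for $x$ if each of $x^\pm$ is joined to $x$ by a good chain at $E_x$ whose first step is $\ell$, and along which the distance to $x$ at most doubles at each later step. For admissible $\Lambda$ and $\|g\|_\infty\le\delta$, Lemma \ref{lem:chain} gives $|u|\le2/\delta$ and
\begin{equation}\label{eq:decay}
|u(z)|\le2\delta^{-1}e^{-\gamma_0|z-x|/8}\le e^{-\alpha|z-x|}\qquad\mbox{for }|z-x|\ge\ell .
\end{equation}
In particular $|u(x\pm\ell)|\le\delta^5$. On $I=\,]x,x+\ell[$ we have
$$(H^g_I-E)(u-\bar u)=-g\bar u-u(x+\ell)e_{x+\ell-1},$$
and similarly on the left. So (S1) yields $\|u-\bar u\|_{\ell^2(I_x)}\le C\delta^{1/2}$. Since $e^{a\ell}\le C\delta^{-1/4}$, we deduce from (S3) and (\ref{eq:decay}) that, for small $\delta$,
\begin{equation}\label{eq:contr}
\|u\|^2\le3/w,\qquad\sum_{z\ne x\ \rm marked}e^{a|z-x|}u(z)^2\le1/2 .
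\end{equation}

\medskip\noindent\underline{Step c). Rounding the eigenvalues.}
By Lemma \ref{lem:fm}, we can fix $k\ge1$ such that, with $L=2^k\ell$,
\begin{equation}\label{eq:L}
\PP(\tau_I>e^{-\gamma_0|I|})\le\delta^2\qquad\mbox{for }|I|\ge L-1 .
\end{equation}
The {\em cut points} of $x$ are $x$ itself and the points at distances
$$\ell,\ 2\ell,\ 4\ell,\ \dots,\ 2^k\ell=L,\ 2L,\ 3L,\ \dots$$
from $x$, up to distance $\delta^{-2}$. For selected $x$, follow the cut points on each side for as long as they form a good chain at $E_x$. Let $\Lambda_x$ be the admissible interval between the two points reached.

We look for $g$, supported on the selected sites, such that
\begin{equation}\label{eq:fix}
g(x)=F_x(\Lambda_x,g)\quad\mbox{at energy }E_x,\quad\mbox{for every selected }x .
\end{equation}
By (\ref{eq:deriv}) and (\ref{eq:contr}), the right side is $\frac12$-Lipschitz on the ball $\|g\|_\infty\le\delta$. By (S2), (\ref{eq:wr}) and (\ref{eq:decay}), $|F_x(\Lambda_x,0)|\le\delta/2$. So (\ref{eq:fix}) has a unique solution in the ball. It is measurable and commutes with the shift. Its value at the origin is the function $g$ of the proposition. By construction, $E_x$ is an eigenvalue of $H^g_{\Lambda_x}$.

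To prove (i), let $\omega,\omega'$ agree on $[-n,n]$, and let $g,g'$ be the corresponding solutions. Put $d(x)=n-D-|x|$, and suppose $d(x)\ge\ell$. The potentials and the marks agree within distance $d(x)$ of $x$. So either $x$ is selected in both configurations, with the same $E_x$, or $g(x)=g'(x)=0$.

In the first case, truncate $\Lambda_x$ at the last cut points within distance $d(x)$. The result is the same admissible interval in both configurations. If an end is moved by this truncation, it stays at distance at least $d(x)/2$ from $x$. By (\ref{eq:wr}) and (\ref{eq:decay}), the truncation therefore changes $F_x$ by at most $4\delta^{-1}e^{-\alpha d(x)/2}$. On the common interval we interpolate between $g$ and $g'$, using (\ref{eq:deriv}) and (\ref{eq:contr}). This gives
$$|g(x)-g'(x)|\le8\delta^{-1}e^{-\alpha d(x)/2}+\tfrac12\sup_ze^{-a|z-x|}|g(z)-g'(z)| .$$
When $d(x)<\ell$ we just use $|g(x)-g'(x)|\le2\delta$. Since $d$ is $1$-Lipschitz and $a\le\alpha/2$, the finite number $Q=\sup_xe^{ad(x)}|g(x)-g'(x)|$ satisfies $Q\le8/\delta+Q/2$. Hence
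$$\var_ng\le\min(2\delta,\,C\delta^{-1}e^{-an})\le C\delta^{1/2}e^{-an/4}.$$

\medskip\noindent\underline{Step d). Finding a partner.}
For $E\in\mathcal E$, let $\rho(E)$ be the probability that $0$ is selected with $E_0=E$. Then $\sum_E\rho(E)\ge\rho_0$. Given all the variables other than $\xi_0$, condition (S2) has probability at most $\delta/(2\lambda)$. Thus $\rho(E)\le C\delta$.

Let $\pi(E)$ be the sum, over $I=\,]0,L[$ and $I=\,]0,2L[$, of the probabilities that $\operatorname{dist}(E,\sigma(H_I))<K_1\delta$. Counting eigenvalues, we get
$$\sum_{E\in\mathcal E}\pi(E)\le K_2L,\qquad K_2=3(8K_1/w+1).$$
Unlike Wegner's estimate, this bound does not involve $\lambda$, which is what makes (A) possible. Call $E$ {\em useful} if
$$\rho(E)\ge\frac{\rho_0}{4|\mathcal E|}\qquad\mbox{and}\qquad\pi(E)\le\frac{4K_2L}{\rho_0}\,\rho(E).$$
The sum of $\rho(E)$ over the useful energies is at least $\rho_0/2$.

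Fix $K\ge3$ with $e^{-\alpha K}\le b^{-3}$, and set
$$\kappa_0=\frac{\rho_0}{20K_2(2K+5)} .$$
The two choices in Lemma \ref{lem:sel} now give (A) and (B). For useful $E$, put $R=\lceil\kappa/\rho(E)\rceil$, so that $\kappa/(C\delta)\le R\le C\kappa/\delta$. Let $R'$ be the first multiple of $L$ not less than $KR$.

For $y\in[R,2R]$, let $y^*$ be the last multiple of $L$ not exceeding $y-L$. We call $y$ a {\em partner at energy $E$} if $0$ and $y$ are selected with $E_0=E_y=E$, and if the following four chains are good:
\begin{itemize}
\item the cut points of $0$ between $-R'$ and $0$;
\item the cut points of $0$ between $0$ and $y^*$, followed by $y$;
\item the images of these two chains under $z\mapsto y-z$.
\end{itemize}
Let $\mathcal P$ be the event that there is a partner at some useful energy. It depends only on the sites $|x|\le C/\delta$.

The selections of $0$ and $y$ are independent, so together they have probability $\rho(E)^2$. The intervals of the four chains at distance at least $2L$ from $\{0,y\}$ are independent of both selections. By (\ref{eq:L}), the probability that one of them is not good is at most
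$$(2K+5)\frac RL\,(\pi(E)+2\delta^2)\le\frac14 .$$
There remain a bounded number of intervals $I$, none containing $0$ or $y$. Integrating (S2) over $\xi_0$ and $\xi_y$, we see that both selections occur while $I$ is not good with probability at most $C\delta^2\,\PP(I\mbox{ not good})=o(\rho(E)^2)$. Hence $y$ is a partner at energy $E$ with probability at least $\rho(E)^2/2$.

These events are disjoint. Indeed $E=E_0$ is unique, so suppose that $y<y'$ are both partners at $E$. Let $u,u'$ be the eigenfunctions of $H^g_{\Lambda_y}$ and $H^g_{\Lambda_{y'}}$ given by (\ref{eq:fix}). Both solve the eigenvalue equation on $[R/2,y']$, and both are $O(e^{-\alpha R/3})$ near $R/2$. The restriction $\phi$ of $u-u(y')u'$ to this interval vanishes at $y'$. Therefore
$$\|(H^g_{]0,y'[}-E)\phi\|=O(e^{-\alpha R/3}),$$
and Lemma \ref{lem:chain} gives $\|\phi\|=o(1)$. But $\phi(y)=1-u(y')u'(y)\ge1/2$ by (\ref{eq:contr}), a contradiction.

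Summing over $y$ and over the useful energies, we obtain
$$\PP(\mathcal P)\ge\sum_{E\ \rm useful}R\,\rho(E)^2/2\ge\kappa\rho_0/4,$$
which is (ii).

\medskip\noindent\underline{Step e). Hybridization.}
Let $y$ be a partner at energy $E$, and let $g$ solve (\ref{eq:fix}). Denote by $\phi_0$ and $\phi_y$ the functions $u$ associated with the sites $0$ and $y$ and the admissible intervals $]-R',y[$ and $]0,y+R'[$. The symmetry of the Green function of $]0,y[$ allows us to put
$$\tau=\phi_0(y-1)=\phi_y(1),\qquad b^{-2R}\le|\tau|\le e^{-\alpha(R-1)} .$$

We compare $F_0(]-R',y[\,,g)$ with $F_0(\Lambda_0,g)=g(0)$, using (\ref{eq:wr}). Note that $\Lambda_0\supset\,]-R',y^*[$. On the left, the Wronskian is at most $|\phi_0(1-R')|\le Cb^{-3R}=o(\tau)$. On the right, we evaluate it at the sites $y^*-1,y^*$. There $|\phi_0|\le b^{2L+1}|\tau|$, as one sees by propagating from $y$, while the function attached to $\Lambda_0$ is at most $e^{-\alpha(y^*-1)}$. Since $L=O(\log R)$, this Wronskian is $o(\tau)$ too. The same argument applies at $y$. Consequently, in $\ell^2(\Z)$,
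\begin{equation}\label{eq:two}
(H^g-E)\phi_0=\tau e_y+o(\tau),\qquad(H^g-E)\phi_y=\tau e_0+o(\tau).
\end{equation}

Let $\hat\phi=\phi/\|\phi\|$, $v_\pm=\hat\phi_0\pm\hat\phi_y$ and $\zeta=\tau/(\|\phi_0\|\,\|\phi_y\|)$. By (\ref{eq:contr}), $|\zeta|\ge w|\tau|/3$. By (\ref{eq:decay}), $\langle\phi_0,\phi_y\rangle=o(1)$. Thus (\ref{eq:two}) can be written
$$(H^g-E)v_\pm=\pm\zeta\big(\langle\phi_0,v_\pm\rangle e_0+\langle\phi_y,v_\pm\rangle e_y\big)+o(\zeta).$$
Let $G'$ be the resolvent at $E$ of $H^g$ on $]-R',y+R'[\,\setminus\{0,y\}$, extended by zero. Lemma \ref{lem:chain} gives $\|G'\|\le1/\delta$. From the definition of $\phi_0$ and $\phi_y$,
$$(H^g-E)G'v_\pm=v_\pm-\langle\phi_0,v_\pm\rangle e_0-\langle\phi_y,v_\pm\rangle e_y+o(1).$$
Here the $o(1)$ consists of the values of $G'v_\pm$ at $1-R'$ and $y+R'-1$. They are small because, by Lemma \ref{lem:chain}, the corresponding rows of $G'$ decay exponentially from the outer ends, while $v_\pm$ decays from $0$ and $y$. Combining the two identities, we find that $\Psi_\pm=v_\pm\pm\zeta G'v_\pm$ satisfies
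\begin{equation}\label{eq:quasi}
\Psi_\pm=v_\pm+o(1),\qquad\|(H^g-E\mp\zeta)\Psi_\pm\|=o(\zeta).
\end{equation}

These functions are supported in $]-R',y+R'[$. If $C$ in (iii) is large enough, the error allowed there is at most $b^{-3R}=o(\zeta)$. So (\ref{eq:quasi}) holds for $H'$ as well, once $E$ is shifted by the constant in (iii).

Let $J_\pm$ be the intervals of length $|\zeta|$ centred at $E\pm\zeta$. Then $\Psi_\pm$ lies in the range of $P_{J_\pm}(H')$ up to $o(1)$. Since $\Psi_\pm(0)^2\ge w/3$ and $\|\Psi_\pm\|^2=2+o(1)$, each $J_\pm$ has spectral mass at least $w/6-o(1)$.

Finally, at time $t=\pi/(2|\zeta|)$, (\ref{eq:quasi}) shows that $e^{itH'}\hat\phi_y$ equals $\hat\phi_0$ up to a phase and an error $o(1)$. Hence $|\langle\hat\phi_y,e^{-itH'}e_0\rangle|^2\ge w/3-o(1)$. As $\hat\phi_y$ is concentrated within distance $\ell$ of $y$, this proves (iii). \fin

\section{The exponential case}\label{sec:exp}

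\noindent{\bf Proof of Theorem \ref{thm:pp}:}
Let $B\ge\sup|V_\omega|$, $b=2B+5$ and $|E|\le B+2$, and now write $\gamma_0=\inf\gamma>0$. Below, $n$ runs through the powers of $2$, and $N$ is a fixed integer, large in terms of $b,\beta,\gamma_0$. Put
$$X_n=n^{-1}\log\|S^E_{V_\omega(n-1)}\cdots S^E_{V_\omega(0)}\|\in[0,\log b].$$
This is $b^n$-Lipschitz in $E$ and in the potential.

From $0\le X_{2n}\le\frac12(X_n+X_n\circ T^n)$ we get
$$\E(X_n-X_n\circ T^n)^2\le4(\E X_n^2-\E X_{2n}^2),$$
and the right side telescopes. Moreover $X_n$ and $X_n\circ T^{Nn}$ are within $Ce^{-n}$ of independent variables, so that
$$\operatorname{Var}X_n\le N^2\,\E(X_n-X_n\circ T^n)^2+Ce^{-n}.$$
Hence $\sum_n\operatorname{Var}X_n\le C$. Also, $\E X_n$ decreases to a limit which is at least $\gamma_0$. It follows that the variables
$$\Theta_n=2X_{2n}\circ T^{-n}-\max(X_n\circ T^{-n},X_n),\qquad Z_n=(\gamma_0-\Theta_n)_+$$
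satisfy, uniformly in $E$,
\begin{equation}\label{eq:Z}
\sum_n\E Z_n^2\le C .
\end{equation}

For $A,A'\in{\rm SL}(2,\R)$ and a unit vector $v$, inserting the projections on $v$ and $v^\perp$ gives
$$\|A'A\|\le\|A'v\|\,\|A\|+\|A'\|\,\|A^{-1}v\| .$$
So every solution $\mathbf u(x)=(u(x),u(x-1))$ obeys $\|\mathbf u(0)\|\le2e^{-n\Theta_n}\max_\pm\|\mathbf u(\pm n)\|$.

Let $R=Nn$. Let $\mathcal G_n$ be the set of $(\omega,E)$ such that $Z_n(T^x\omega,E)\le\gamma_0/2$ for all $x\in n\Z\cap[4R,11R]$. On $\mathcal G_n$, for large $n$, iteration yields
\begin{equation}\label{eq:barrier}
\|\mathbf u(x)\|\le e^{-\gamma_0R/3}\max_{|j|\le N}\|\mathbf u(x+jn)\|,\qquad x\in n\Z\cap[5R,10R].
\end{equation}

For $r\ge0$, let $\mu^r_\omega$ be the spectral measure of $e_{-r}$, and put $Q^r=\PP(d\omega)\mu^r_\omega(dE)$ and $\nu=\E\mu^r_\omega$. Fix $\omega$, and let $P$ be the spectral projector of $H_\omega$ on $\{E:(\omega,E)\in\mathcal G_n\}$. Integrating the square of (\ref{eq:barrier}) in the eigenfunction expansion gives
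$$\|Pe_{5R}\|+\|Pe_{5R-1}\|\le Ce^{-\gamma_0R/3}.$$
Let $\omega'$ be obtained by resampling the $\omega_x$ with $x>6R$, and let $\chi$ be the indicator of $x<5R$. With $c=\min(\beta,\gamma_0/3)$, the Hilbert--Schmidt norm satisfies
$$\|H_{\omega'}\chi P-\chi PH_\omega\|_2\le Ce^{-cR}.$$

For bounded self-adjoint $A,A'$, bounded $Y$ and Lipschitz $\phi$, one has \cite{Ki}
$$\|\phi(A')Y-Y\phi(A)\|_2\le{\rm Lip}(\phi)\,\|A'Y-YA\|_2 .$$
Take $Y=\chi P$ and $\phi=Z_{2n}(T^x\omega,\cdot)$ with $x\ge8R$, so that ${\rm Lip}(\phi)\le Cb^{4n}$. Applying the adjoint of the operator on the left to $e_{-r}$, we get
$$\|\phi(H_\omega)Pe_{-r}\|\le\|\phi(H_{\omega'})e_{-r}\|+Ce^{-n}.$$
Up to $Ce^{-n}$, the function $\phi$ depends only on the $\omega_z$ with $z>6R$, and these are independent of $\omega'$. We square, average, and sum over the boundedly many $x$ in the definition of $\mathcal G_{2n}$. The result is
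$$Q^r(\mathcal G_n\setminus\mathcal G_{2n})\le C\int\E Z_{2n}^2\,d\nu+Ce^{-n}.$$
By (\ref{eq:Z}) this is summable in $n$, uniformly in $r$.

On the other hand, for fixed $n$, $Z_n^2$ is a uniform limit of polynomials in $E$ with bounded measurable coefficients. Since the shift is mixing,
$$\limsup_{r\to\infty}Q^r(\mathcal G_n^c)\le C\int\E Z_n^2\,d\nu,$$
which tends to zero as $n\to\infty$. Now $Q^r$ is the image of $Q^0$ under $T^r$. Therefore, for $Q^0$-almost every $(\omega,E)$, there is an $r$ such that $(T^r\omega,E)\in\mathcal G_n$ for all large $n$.

By (\ref{eq:barrier}), every polynomially bounded solution at such an energy decays exponentially at $+\infty$. The sites between multiples of $n$ cost only a factor $b^n\le e^{\gamma_0R/6}$. The same reasoning applies at $-\infty$. Schnol's theorem and stationarity finish the proof. \fin

\medskip
\noindent{\bf Proof of Theorem \ref{thm:dyn}:}
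We return to the notation of section \ref{sec:thm}, with $\varphi(n)=e^{-\beta n}$. Let $f\in\X_0$. By Theorem \ref{thm:pp}, $\Phi(f)>0$. Apply Proposition \ref{prop} in form (B), and put
$$f_\delta=f+\tilde g+\lambda'\xi'_0,$$
without the term $\eta\theta_0$. Since $\beta\le a/4$, we have $\|f_\delta-f\|_\varphi\to0$. By (\ref{eq:far}) with $t_0=\lambda'^2$ and Wegner's estimate,
$$\sup_E|\gamma_{f_\delta}-\gamma_f|\le C\kappa+o(1),$$
with $C$ independent of $\kappa$. We fix $\kappa$ so small that $f_\delta\in\X_0$ for small $\delta$.

By (ii) and (iii) of the proposition, the quantity $\E\sup_tr^{(q)}_{e_0,\R}(t)$ associated with $f_\delta$ tends to infinity as $\delta\to0$. This quantity is lower semicontinuous on $\X$. So the set where it exceeds $n$ for $q=1/n$ is open and dense.

Next, let $\mathcal U_n$ be the event that there are $x,z,t$ with
$$|z-x|\ge n,\qquad|x|\le|z-x|^2,\qquad|\langle e_z,e^{-itH_\omega}e_x\rangle|>|z-x|^{-1}.$$
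Its probability is lower semicontinuous on $\X$. There are $\lfloor\delta^{-1/2}\rfloor$ independent translates of $\mathcal P$, centred at sites $|x|\le C\delta^{-3/2}$. One of them occurs with probability $1-o(1)$. Then (iii) provides a site $z$, with $|z-x|$ of order $1/\delta$, where the amplitude is at least of order $\delta^{1/2}$. So $\PP(\mathcal U_n)\to1$ for $f_\delta$, and the set $\{\PP(\mathcal U_n)>1-1/n\}$ is open and dense.

By Baire's theorem, some $f\in\X$ belongs to all these sets. Since the events $\mathcal U_n$ decrease with $n$, this $f$ has all the stated properties. \fin

\medskip
{\em Remark}: The proof of Theorem \ref{thm:dyn} does not show that $\sup_tr^{(q)}_{e_0,\R}(t)$ is infinite almost surely. We expect that this can be arranged, but it would require an estimate on the joint law of the partners of neighbouring sites. We also expect Theorem \ref{thm:main} to hold on $\Z^d$ at strong disorder, with a uniform decay rate of the Green function in place of (i). The determinant identities of section \ref{sec:pairs} are not available there, and we leave this case open.

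\begin{thebibliography}{99}\small
\bibitem{AW} M. Aizenman, S. Warzel, {\em Random Operators}, Graduate Studies in Mathematics 168, AMS (2015).
\bibitem{ADZ1} A. Avila, D. Damanik, Z. Zhang, Schr\"odinger operators with potentials generated by hyperbolic transformations: I. Positivity of the Lyapunov exponent, Invent. Math. 231 (2023).
\bibitem{ADZ2} A. Avila, D. Damanik, Z. Zhang, Schr\"odinger operators with potentials generated by hyperbolic transformations: II. Large deviations and Anderson localization, arXiv:2402.00215.
\bibitem{AS} J. Avron, B. Simon, Singular continuous spectrum for a class of almost periodic Jacobi matrices, Bull. Amer. Math. Soc. 6 (1982).
\bibitem{BD} M. Boshernitzan, D. Damanik, Generic continuous spectrum for ergodic Schr\"odinger operators, Commun. Math. Phys. 283 (2008).
\bibitem{CL} R. Carmona, J. Lacroix, {\em Spectral Theory of Random Schr\"odinger Operators}, Birkh\"auser (1990).
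\bibitem{Cr} W. Craig, Pure point spectrum for discrete almost periodic Schr\"odinger operators, Commun. Math. Phys. 88 (1983).
\bibitem{DGK} D. Damanik, A. Gorodetski, V. Kleptsyn, Localization for random Schr\"odinger operators defined by block factors, arXiv:2504.08153.
\bibitem{DSS} D. Damanik, R. Sims, G. Stolz, Localization for discrete one-dimensional random word models, J. Funct. Anal. 208 (2004).
\bibitem{DBG} S. De Bi\`evre, F. Germinet, Dynamical localization for the random dimer Schr\"odinger operator, J. Stat. Phys. 98 (2000).
\bibitem{DMS} R. del Rio, N. Makarov, B. Simon, Operators with singular continuous spectrum II. Rank one operators, Commun. Math. Phys. 165 (1994).
\bibitem{DWP} D. Dunlap, H.-L. Wu, P. Phillips, Absence of localization in a random-dimer model, Phys. Rev. Lett. 65 (1990).
\bibitem{FQ} B. Fayad, Y. Qu, Continuous spectrum for a class of smooth mixing Schr\"odinger operators, arXiv:1610.02462.
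\bibitem{Go} A. Gordon, Pure point spectrum under 1-parameter perturbations and instability of Anderson localization, Commun. Math. Phys. 164 (1994).
\bibitem{JS} S. Jitomirskaya, H. Schulz-Baldes, Upper bounds on wavepacket spreading for random Jacobi matrices, Commun. Math. Phys. 273 (2007).
\bibitem{JSS} S. Jitomirskaya, H. Schulz-Baldes, G. Stolz, Delocalization in random polymer models, Commun. Math. Phys. 233 (2003).
\bibitem{JSim} S. Jitomirskaya, B. Simon, Operators with singular continuous spectrum III. Almost periodic Schr\"odinger operators, Commun. Math. Phys. 165 (1994).
\bibitem{Ki} F. Kittaneh, On Lipschitz functions of normal operators, Proc. Amer. Math. Soc. 94 (1985).
\bibitem{KS} H. Kunz, B. Souillard, Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires, Commun. Math. Phys. 78 (1980).
\bibitem{Mo} N. F. Mott, Conduction in non-crystalline systems IV. Anderson localization in a disordered lattice, Phil. Mag. 22 (1970).
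\bibitem{Po} J. P\"oschel, Examples of discrete Schr\"odinger operators with pure point spectrum, Commun. Math. Phys. 88 (1983).
\bibitem{Si} B. Simon, Operators with singular continuous spectrum I. General operators, Ann. of Math. 141 (1995).
\end{thebibliography}

\end{document}
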